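\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cat}{\mathcal{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\hn}{\mathcal{H}^{n}}
\newcommand{\hb}{\mathcal{H}^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\tn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
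\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title[Infinitely many minimal hypersurfaces with a fixed angle]{Infinitely many smooth minimal hypersurfaces with a fixed angle at the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact Riemannian manifold of dimension at least three with strictly mean convex boundary contains, for every $\theta\in(0,\pi)$, infinitely many properly embedded minimal hypersurfaces which meet the boundary with angle $\theta$. They are smooth in every dimension, and no symmetry or genericity is assumed. They are found by a max-min construction for the capillarity functional among thin films with many small holes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and main result}
Let $\M$ be a compact Riemannian manifold with boundary, of dimension $n+1$. Minimal hypersurfaces of $\M$ which meet $\de\M$ with a constant angle $\theta$ describe equilibrium interfaces between two fluids in a container. The two basic questions about them are whether they exist and how many there are.

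General answers to the first question have come from min-max theory. De Masi and De Philippis \cite{DD} found one such surface in every uniformly convex domain of $\R^3$, and Li, Zhou and Zhu \cite{LZZ} independently developed the theory in three-manifolds. In \cite{DD} the extension to higher dimension is proposed as a problem, and is reduced to curvature estimates for stable capillary hypersurfaces. After the work of Chodosh, Edelen and Li \cite{CEL} on minimizers, Wang and Zhang \cite{WZ} proved these estimates for $n\le4$, and for $n\le 6$ if $\theta$ is close to $\pi/2$. They cannot hold in all dimensions, because there are singular minimizing capillary cones \cite{FTW}.

The second question is the capillary version of Yau's conjecture on the existence of infinitely many closed minimal hypersurfaces, proved for $2\le n\le 6$ by Song \cite{Song} after the work of Marques and Neves \cite{MN}. In the same dimensions Z.~Wang \cite{Wang} settled the free boundary case $\theta=\pi/2$. These proofs use the topology of the space of cycles modulo $2$, and thus the fact that a set and its complement have the same energy. This symmetry is lost when $\theta\neq\pi/2$.

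We answer both questions, for all angles and in all dimensions $n\geq 2$, when the boundary is strictly mean convex.

\begin{theorem}\label{thm:main}
Let $\M$ be a smooth compact Riemannian manifold of dimension $n+1\ge3$, with non-empty strictly mean convex boundary, and let $\theta\in(0,\pi)$. Then $\M$ contains infinitely many smooth, compact, connected, properly embedded minimal hypersurfaces which meet $\de\M$ with constant angle $\theta$.
\end{theorem}

Here \emph{properly embedded} includes the condition $\Sigma\cap\de\M=\de\Sigma$. To our knowledge, for $\theta\ne\pi/2$ the theorem is new already for uniformly convex domains of $\R^3$. In high dimension, the results quoted above do not give even one smooth solution, also when $\theta=\pi/2$.

Theorem \ref{thm:main} is the case $\kappa=0$ of the following statement, which also describes the solutions. We denote by $N$ the exterior unit normal of $\de\M$ and by $H=\dive_{\de\M}N$ its mean curvature.

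\begin{theorem}\label{thm:precise}
Let $(\M,g)$ be a smooth Riemannian manifold of dimension $n+1\geq3$, let $S$ be a compact connected component of $\de\M$, and let $\theta\in(0,\pi)$. Let $\kappa\in C^\infty(\M)$ satisfy
\[
b:=H+\kappa>0\qquad\text{on }S .
\]
Then for every sufficiently large integer $k$ there is a region $\Omega_k\subset\M$, bounded by a part of $S$ and by a smooth, compact, properly embedded hypersurface $\Sigma_k$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Sigma_k$ has mean curvature $\kappa$ with respect to the exterior normal of $\Omega_k$, and it meets $S$ with angle $\theta$, measured inside $\Omega_k$;
\item $\Sigma_k$ is diffeomorphic to $S$ with $k$ disjoint balls removed;
\item as $k\to\infty$, $\Sigma_k$ converges to $S$ in the Hausdorff distance and as a varifold with multiplicity one, and
$\sin\theta\,\hb\llcorner\de\Sigma_k\stackrel{*}{\rightharpoonup} b\,\hn\llcorner S$;
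\item around each boundary component, the dilations of $\Sigma_k$ by the factor $k^{1/(n-1)}$ converge to one and the same piece of catenoid.
\end{enumerate}
\end{theorem}

For instance, every smooth uniformly convex domain of $\R^3$ contains embedded minimal surfaces of genus zero with any contact angle and any large number of boundary components. Moreover, every compact manifold with boundary, of dimension at least three, contains infinitely many smooth capillary hypersurfaces with any given angle and any constant mean curvature $\kappa>-\min H$.

The closest earlier examples are free boundary minimal surfaces in the unit ball of $\R^3$ which converge to the boundary sphere. They have been studied through the Steklov problem by Karpukhin and Stern \cite{KS} and by Karpukhin, Kusner, McGrath and Stern \cite{KKMS}, and constructed by gluing by Kapouleas and Zou \cite{KZ}. These works use the special geometry of the ball. Our construction is also related to the doublings introduced by Kapouleas \cite{KY,KM}, and especially to the work of Chu and Stern \cite{CS}. They double minimal surfaces of index one in generic closed three-manifolds, placing the necks by minimizing a Coulomb energy. We owe to their paper the idea that an extremal problem of this type can replace symmetry.

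\subsection{Sketch of the argument and structure of the paper}
We look for a critical point of the capillarity energy in the form of a thin film $\{0\le t<u(x)\}$, where $x\in S$ and $t$ is the distance from $S$. To first order $u$ should solve $-\Delta u=b$, which is impossible on a closed manifold. We therefore open $k$ holes, through which the interface descends to $S$ along small catenoids cut at the angle $\theta$. Each of these necks absorbs a part of the flux $\int_S b$.

In Section \ref{sec:necks} we replace a graph over a small ball $B_\rho(x)$ by a neck with the same boundary values, as in the Cauchy data matching of Mazzeo and Pacard \cite{MP}. The hole is constrained to be centered at $x$, so the angle condition holds only up to a Lagrange multiplier. The replacement changes the energy by an amount $W_x(u)$. For a finite set $X\subset S$ we can then consider
\[
(\text{energy of the graph of }u)+\sum_{x\in X}W_x(u).
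\]
This functional is defined on functions on the whole of $S$, wherever the holes are, so that different sets $X$ can be compared directly.

The first key point is that $W_x(u)$ is approximately a positive multiple of $u(x)^n$, which is convex. The necks thus act as a large positive zero order term, much like the holes in the homogenization theory of Cioranescu and Murat \cite{CM}. Since $b>0$, the film itself is a strict supersolution of the linearized equation. This gives estimates which are uniform in $X$, and it is the reason why we need no non-degeneracy assumption. In Sections \ref{sec:model} and \ref{sec:films} we obtain in this way a local minimizer $u_X$, with energy $J(X)$, for every set $X$ whose points are at distance at least a small multiple of $k^{-1/n}$.

We then maximize $J$ among these sets. The second key point, proved in Section \ref{sec:max}, is that a maximizer does not saturate the distance constraint. We do not expand $J$, since the errors coming from $k$ necks could hide the effect of one of them. Instead we estimate, by convexity, the change of $J$ when a single hole is closed and opened elsewhere. The new position is chosen by adapting an argument of Lieb for Coulomb systems, which is presented in \cite{RSe}. In Section \ref{sec:proof} we conclude that all the multipliers vanish. The linear analysis on the catenoid is in Appendix \ref{app}.

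We end with some comments on the assumptions. Let $\kappa=0$. By the identity \eqref{eq:flux} below, minimal hypersurfaces with boundary on $S$ can converge to $S$ only if $H\geq0$. Theorem \ref{thm:precise} may fail if $H\equiv0$, as the maximum principle shows in the flat manifold $\mathbb T^n\times[0,\infty)$. We do not treat the case in which $H\ge 0$ vanishes on a part of $S$, nor boundaries of class $C^{2,\alpha}$ as in \cite{DD}. Finally, our method avoids the curvature estimates conjectured in \cite{DD}, and says nothing about their validity for $n=5,6$.

\section{Notations}

\subsection{Basic notations}
We work under the assumptions of Theorem \ref{thm:precise}. Near $S$ we use Fermi coordinates $(x,t)$, so that $N=-\de_t$, and we extend $g$ and $\kappa$ smoothly to small negative $t$. Unless otherwise stated, $\nabla$, $\Delta$, $\dist$ and the open balls $B_r(x)$ refer to $S$, and functions on $S$ are identified with measures through $\hn\llcorner S$. We set $\omega=\hb(\mathbb S^{n-1})$.

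Given $x\in S$ and an orthonormal basis of $T_xS$, let $y\in\R^n$ be the corresponding normal coordinates on $S$, and $r=|y|$. We call $(y,t)$ the \emph{coordinates at $x$}. In them
\begin{equation}\label{eq:metric}
g=\mathrm{d}t^2+g_{ij}(y,t)\dif y^i\dif y^j,\qquad g_{ij}=\delta_{ij}+O(|y|^2+|t|),
\end{equation}
and the derivatives of $g_{ij}$ with respect to $x$ and to the basis are $O(|y|^2+|t|)$ too. Our constructions are $O(n)$-equivariant, so the choice of the basis is irrelevant.

\subsection{Capillarity free energy}
Let $\Omega$ be a region near $S$, bounded by a part of $S$ and by a hypersurface $\Sigma$ transversal to $S$. We call $D=S\setminus\Omega$ its \emph{dry set} and define
\[
F(\Omega)=\hn(\Sigma)+\cos\theta\,\hn(D)-\int_\Omega\kappa .
\]
For $\kappa=0$ this is the functional of \cite{DD}, evaluated on $\M\setminus\Omega$. Let $\nu$ be the exterior normal of $\Omega$, let $H_\Sigma=\dive_\Sigma\nu$, and let $\zeta$ be the exterior conormal of $D$ in $S$. The contact angle $\Theta\in(0,\pi)$ is given by $\cos\Theta=\nu\cdot\de_t$, and the exterior conormal $\eta$ of $\Sigma$ satisfies $\eta\cdot N=\sin\Theta$. For a variation field $V$ tangent to $S$ along $S$,
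\begin{equation}\label{eq:fv}
\delta F[V]=\int_\Sigma(H_\Sigma-\kappa)\,V\cdot\nu\dif\hn+\int_{\de D}(\cos\theta-\cos\Theta)\,V\cdot\zeta\dif\hb .
\end{equation}

The energy of the subgraph of a positive function $u$ over $U\subset S$ is
$A(u;U)=\int_U a(x,u,\nabla u)$,
where $a$ is smooth, strictly convex in the last variable, and
\begin{equation}\label{eq:a}
a(x,t,p)=1-b(x)t+\tfrac12|p|^2+O\big(t^2+|t||p|^2+|p|^4\big).
\end{equation}

\subsection{The capillary catenoid}\label{subsec:cat}
Let $\cat\subset\R^n\times[0,\infty)$ be the rotationally symmetric minimal hypersurface whose profile $(r(s),t(s))$, $s\geq0$, is given by
\[
r'=\cos\vartheta,\qquad t'=\sin\vartheta,\qquad \vartheta'=-(n-1)\frac{\sin\vartheta}{r},
\]
with $t(0)=0$, $\vartheta(0)=\theta$ and $r(0)^{n-1}\sin\theta=1$. Then $r^{n-1}\sin\vartheta\equiv1$. The hypersurface $\cat$ is embedded, has normal $\nu=(-\sin\vartheta\, y/r,\cos\vartheta)$, and meets $\{t=0\}$ with angle $\theta$. Outside a compact set it is the graph of a radial function $Z$ with
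\[
Z'(r)=(r^{2n-2}-1)^{-1/2}.
\]
Thus $Z$ has a finite positive limit if $n\ge3$, and $Z(r)=\log r+O(1)$ if $n=2$.

Let $\mathcal J=\Delta_\cat+|A_\cat|^2$ be the Jacobi operator. The variation of the contact angle under a deformation with normal speed $\psi$ is a Robin operator applied to $\psi$, see \cite[Appendix]{RS}. It vanishes on the Jacobi fields $\sin\vartheta\,y_i/r$ of the horizontal translations, so it is a non-zero multiple of $\de_s(\psi/\sin\vartheta)$.

On $\cat_\ell=\cat\cap\{r\le\ell\}$ we use two weighted norms. The norm $\|\psi\|_*$ is the supremum over $\cat_\ell$ of $r^{n-2}$ times the scale invariant $C^{2,1/2}$ norm of $\psi$ on the intrinsic ball of radius $r/10$. The norm $\|\cdot\|_{**}$ is defined in the same way with $r^{n+1/2}$ and $C^{0,1/2}$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:cat}
For $\ell$ large, the problem
\[
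\mathcal J\psi=f_1\ \text{ in }\cat_\ell,\qquad
\de_s\Big(\frac{\psi}{\sin\vartheta}\Big)-\mu\cdot y=f_2\ \text{ on }\de\cat,\qquad
\int_{\de\cat}\psi\,y=f_3,\qquad \psi=0\ \text{ on }\{r=\ell\}
\]
has a unique solution $(\psi,\mu)\in C^{2,1/2}(\cat_\ell)\times\R^n$, and
\[
\|\psi\|_*+|\mu|\le C\big(\|f_1\|_{**}+\|f_2\|_{C^{1,1/2}}+|f_3|\big)
\]
with $C$ independent of $\ell$.
\end{lemma}

\subsection{Scales}
We fix a small constant $c\in(0,1)$, depending only on $S$ and $b$, whose value is chosen in Section \ref{sec:max}. Given $k$, we define
\begin{equation}\label{eq:scales}
q=\frac1k\int_Sb=d^{\,n}=\omega\e^{n-1},\qquad \rho=cd,\qquad \ell=\frac\rho\e,\qquad h=\e Z(\ell),\qquad \gamma=\sqrt{h\ell}.
\end{equation}
Here $q$ will be the flux of a neck, $\e$ its size, $d$ the typical distance between necks, and $h$ the thickness of the film.

All statements are meant for $k$ large. Constants $C$ may depend on $c$ and on the data, but not on $k$. The symbol $o(\cdot)$ refers to $k\to\infty$ with $c$ fixed. All estimates are uniform with respect to the points, finite sets and functions in the classes under consideration. Since $\ell^{1-n}$ is a constant multiple of $d$, and $h=\rho Z(\ell)/\ell$, we have
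\begin{equation}\label{eq:rel}
\e\le Ch,\qquad d^2=o(h),\qquad h=o(d),\qquad \gamma=o(1),\qquad \gamma\sqrt h=o(d).
\end{equation}

\subsection{Function spaces}
For a function or a tensor $w$, on a domain of $S$ or on a sphere $\de B_\rho(x)$, we set
\[
\|w\|_j=\sum_{i\le j}d^{\,i}\sup|\nabla^iw|+d^{\,j+1/2}[\nabla^jw]_{1/2},
\qquad
\tn w=\frac{\sup|w|}{h}+\frac{\|\nabla w\|_1}{\sqrt h},
\]
where the H\"older seminorm is taken over pairs of points at distance at most $\rho$. We will often use that
\begin{equation}\label{eq:osc}
\|w\|_2\le\sup|w|+d\sqrt h\,\tn w,\qquad d\sqrt h=o(h).
\end{equation}
Likewise, the oscillation of $w$ on a ball or a sphere of radius $O(d)$ is at most $Cd\sqrt h\,\tn w$.

Let $\sigma_x$ be the uniform probability measure on $\{|y|=\rho\}$ in the coordinates at $x$, and let $m_x(u)=\int u\dif\sigma_x$.

\begin{defi}[Admissible sets]
A non-empty finite set $X\subset S$ is \emph{admissible} if its points are at mutual distance larger than $3\rho$. Its \emph{pieces} are the closed balls $\overline{B_\rho(x)}$, $x\in X$, and the closure of their complement. We set $\sigma_X=\sum_{x\in X}\sigma_x$.
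\end{defi}

Norms on $S$ are computed on each piece, and then the maximum is taken. We denote by $\B_X$ the space of continuous functions on $S$ which are $C^{2,1/2}$ on each piece, with norm $\tn\cdot$. We denote by $\D_X$ the space of measures $f+q\,j\,\sigma_X$, where $f$ is $C^{0,1/2}$ on each piece and $j$ is $C^{1,1/2}$ on the spheres, with norm $\|f\|_0+\|j\|_1$. Note that the density of $q\sigma_x$ with respect to $\hb$ is comparable to $d$.

\begin{lemma}\label{lem:area}
The differential of $A(\cdot\,;S)$ at $u\in\B_X$ is $-\Delta u-b+\Rem(u)$, where $\Rem$ is a smooth map into $\D_X$. On bounded subsets of $\B_X$, both $\Rem$ and $D\Rem$ are $o(1)$. The same holds for the Euler--Lagrange operator on a single ball $B_\rho(x)$, with the norm $\|\cdot\|_0$ in the target.
\end{lemma}
\begin{proof}
By \eqref{eq:a}, $\Rem(u)=-\dive\big(a_1(x,u,\nabla u)\big)+a_0(x,u,\nabla u)$ with smooth $a_1=O(|t||p|+|p|^3)$ and $a_0=O(|t|+|p|^2)$. On bounded sets $\|a_1\|_1\le Ch^{3/2}$ and $\|a_0\|_0\le Ch$, and the same bounds hold for their differentials in $u$. The divergence consists of a function on the pieces and of the normal jumps of $a_1$ on the spheres. Both have norm at most $Ch^{3/2}/d=o(1)$ in $\D_X$.
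\end{proof}

\section{Replacements by necks}\label{sec:necks}
In this section we fix $x\in S$ and work in the cylinder $\{|y|\le\rho\}$, in the coordinates at $x$.

\begin{defi}[Necks]
A \emph{neck} with boundary value $f\colon\de B_\rho(x)\to(0,\infty)$ is a region of the cylinder whose interface $\Sigma$ is an embedded $C^{2,1/2}$ copy of $\mathbb S^{n-1}\times[0,1]$ with the following properties. Near one boundary component, $\Sigma$ is the graph of a function $U$ with $U=f$ on $\de B_\rho(x)$. The other component is $\Sigma\cap S$; there $\Sigma$ is transversal to $S$, and it bounds the dry set $D\subset B_\rho(x)$. Moreover, for some $\mu\in\R^n$,
\begin{equation}\label{eq:neck}
H_\Sigma=\kappa,\qquad \sqrt{\det g_{ij}}\,(\cos\theta-\cos\Theta)=\mu\cdot y\ \text{ on }\de D,\qquad \int_Dy\dif y=0 .
\end{equation}
\end{defi}

By \eqref{eq:fv}, if a neck is deformed in the cylinder, keeping the coordinates fixed, then
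\begin{equation}\label{eq:fvneck}
\delta F=\mu\cdot\delta\!\int_Dy\dif y+\int_{\de B_\rho(x)}a_p(\cdot,f,\nabla U)\cdot\de_r\;\delta f\dif\hb .
\end{equation}

We fix $\Lambda>1$, on which the constants may depend, and consider the convex set
\[
\OO=\{f\in C^{2,1/2}(\de B_\rho(x)) : f>h/\Lambda,\ \tn f<\Lambda\}.
\]

\begin{proposition}[Existence of necks]\label{prop:neck}
For every $f\in\OO$ there are a function $v$ on $B_\rho(x)$, whose graph has mean curvature $\kappa$, and a neck $\Omega_x[f]$, both with boundary value $f$. They depend smoothly on $(x,f)$ and have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\tn v\le C$. For any fixed $K$ and for $k$ large, there is no other such function with norm at most $K$.
\item The neck lies in $\{0\le t\le Ch\}$. Its interface, dilated by $1/\e$, is $o(1)$-close in $C^2$ on compact sets to $(m_x(f)/h)\,\cat$. Over $\{C\e\le r\le\rho\}$ it is the graph of a function $U$ with $|\nabla(U-v)|\le C(\e/r)^{n-1}$.
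\item The differential of
\[
W_x(f):=F(\Omega_x[f])-A(v;B_\rho(x))
\]
is a measure $q\,j_x(f)\,\sigma_x$ with $\osc j_x(f)\le C\gamma$. The map $f\mapsto j_x(f)-(f/h)^{n-1}$ is smooth from $(\OO,\tn\cdot)$ to $(C^{1,1/2},\|\cdot\|_1)$, and it is $o(1)$ together with its differential.
\end{enumerate}
\end{proposition}

\begin{proof}
We divide the proof into five steps.

\step{Step 1: the graph.} We have to solve $-\Delta v=b-\Rem(v)$ with $v=f$ on the boundary. The solution $v_0$ of the problem without $\Rem$ is affine in $f$. Schauder estimates for $v_0-m_x(f)$ show that $v_0$ and its differential in $f$ are bounded in the norm $\tn\cdot$. The inverse of the Dirichlet Laplacian has norm at most $Cd/\sqrt h$ from $\|\cdot\|_0$ to $\tn\cdot$. By Lemma \ref{lem:area}, the contraction principle applies in every fixed large ball. This gives (a), and shows that $D_fv$ is bounded.

\step{Step 2: the approximate neck.} As $k\to\infty$, the function $\lambda\mapsto\lambda Z(\ell/\lambda)/Z(\ell)$ converges to the identity in $C^1_{\rm loc}(0,\infty)$. We can thus define $\lambda=\lambda(f)$, in a fixed compact interval $I\subset(0,\infty)$ containing $1$, by
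\[
\e\lambda Z(\ell/\lambda)=v(0).
\]
By \eqref{eq:osc}, applied to $v$ and to $D_fv$,
\begin{equation}\label{eq:lambda}
f\mapsto\lambda(f)-f/h\quad\text{is $o(1)$ in $\|\cdot\|_1$, together with its differential.}
\end{equation}

We now dilate the coordinates and the metric by $1/\e$. The cylinder becomes $\{r\le\ell\}$ and $v$ becomes $\hat v(y)=v(\e y)/\e$, with
\begin{equation}\label{eq:vhat}
\e|\hat v|\le Ch,\qquad|\nabla\hat v|+\ell|D^2\hat v|\le C\sqrt h .
\end{equation}
Here and in the next step, pointwise bounds include the corresponding scale invariant H\"older bounds.

Fix $R$ such that $\lambda\cat\cap\{r\ge R/4\}$ is the graph of $\lambda Z(r/\lambda)$ for every $\lambda\in I$. Choose diffeomorphisms $\iota_\lambda\colon\cat\to\lambda\cat$ which preserve $y$ on $\{r\geq R/2\}$. Choose vector fields $T_\lambda$ along $\iota_\lambda$ which are transversal to $\lambda\cat$, horizontal on the boundary, and equal to $\de_t$ on $\{r\ge R/2\}$. We take both to be $O(n)$-equivariant and smooth in $\lambda$. Let $\chi$ be a radial cut-off function, equal to $0$ for $r\le R$ and to $1$ for $r\ge2R$. For a function $\varphi$ on $\cat_\ell$ which vanishes on $\{r=\ell\}$, consider the hypersurface parametrized by
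\begin{equation}\label{eq:param}
\iota_\lambda+\varphi\,T_\lambda+\chi\,(\hat v-\hat v(0))\,\de_t .
\end{equation}
Its inner boundary lies in $\{t=0\}$. For $r\geq2R$ it is the graph of $\hat v+w$, where
\[
w=z+\varphi,\qquad z=\lambda Z(r/\lambda)-\lambda Z(\ell/\lambda),
\]
so it has the required outer boundary. We write the three equations \eqref{eq:neck} for this hypersurface, in the dilated variables, as $\Psi(f,\varphi,\mu)=0$. We use the norms of Lemma \ref{lem:cat}, and take $(\varphi,\mu)$ in a small fixed ball. The map $\Psi$ is smooth, also in $x$: the only ingredient of finite regularity is $\hat v$, which enters only where \eqref{eq:param} preserves $y$.

\step{Step 3: estimates on $\Psi$.} Write $\Psi=\Psi_0(\lambda,\varphi,\mu)+\Psi_1(f,\varphi,\mu)$, where $\Psi_0$ is the map obtained when $g$ is Euclidean, $\kappa=0$ and $v$ is constant. Then $\Psi_0(\lambda,0,0)=0$. Up to non-zero constant factors, the differential of $\Psi_0$ in $(\varphi,\mu)$ at this point is the operator of Lemma \ref{lem:cat} on $\lambda\cat$, applied to $\psi=(T_\lambda\cdot\nu)\varphi$. Hence it has a uniformly bounded inverse.

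The second derivatives of $\Psi_0$ in $(\lambda,\varphi,\mu)$ are uniformly bounded. This is clear on $\{r\le 3R\}$. For $r\geq2R$ the first component of $\Psi_0$ is, with Euclidean operators,
\[
-\Delta\varphi+\dive\big(Q(\nabla z+\nabla\varphi)-Q(\nabla z)\big),\qquad Q(p)=p-\frac{p}{\sqrt{1+|p|^2}} .
\]
The first term is linear. Since $Q$ vanishes to third order, the second term and its derivatives in $(\lambda,\varphi)$ are $O(r^{2-3n})$, hence bounded in $\|\cdot\|_{**}$.

We claim that
\begin{equation}\label{eq:psi1}
\text{$\Psi_1$ and its differential in $(f,\varphi,\mu)$ have norm at most $C\gamma$.}
\end{equation}
On $\{r\le3R\}$ the dilated metric is $O(\e)$-close to the Euclidean one with all derivatives, the prescribed curvature is $O(\e)$, and $\hat v-\hat v(0)=O(\sqrt h)$ together with its differential in $f$. There we get the bound $C\sqrt h$.

For $r\ge2R$, the first component of $\Psi$ is the value at $\hat v+w$ of an operator
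\[
u\mapsto-\alpha[u]:D^2u+\e\beta[u],\qquad \alpha[u]=\alpha(\e y,\e u,\nabla u),\quad\beta[u]=\beta(\e y,\e u,\nabla u).
\]
Here $\alpha$ and $\beta$ are smooth and independent of $k$, and $\alpha(0,0,\cdot)$ is the Euclidean coefficient. This operator vanishes at $\hat v$, so
\begin{equation}\label{eq:three}
\Psi_1=-\big(\alpha[\hat v+w]-\alpha(0,0,\nabla w)\big):D^2w-\big(\alpha[\hat v+w]-\alpha[\hat v]\big):D^2\hat v+\e\big(\beta[\hat v+w]-\beta[\hat v]\big).
\end{equation}
Since $w$ vanishes at $r=\ell$, we have
\begin{equation}\label{eq:w}
|\nabla w|+r|D^2w|\le Cr^{1-n},\qquad \e|w|\le C\min\{h,\rho\, r^{1-n}\}.
\end{equation}
Moreover $\e r\le\rho\le\sqrt h$. By \eqref{eq:vhat} and \eqref{eq:w}, the first difference in \eqref{eq:three} is $O(\sqrt h)$ and the other two are $O(r^{1-n})$. Therefore
\[
|\Psi_1|\le C\sqrt h\,r^{-n}\le C\gamma\,r^{-n-1/2}.
\]
A variation of $(f,\varphi)$ of unit norm produces variations of $\hat v$ and $w$ which again satisfy \eqref{eq:vhat} and \eqref{eq:w}. The variations of the three differences are then $O(\sqrt h)$, $O(r^{1-n})$ and $O(r^{1-n})$ as well. Differentiating \eqref{eq:three}, we obtain \eqref{eq:psi1}.

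\step{Step 4: the neck.} By Step 3 and the contraction principle, the equation $\Psi=0$ has a unique solution $(\varphi,\mu)$ in a small fixed ball. It has norm at most $C\gamma$ and is smooth in $(x,f)$. At this solution $\de_\lambda\Psi_0=O(\gamma)$. Differentiating the equation in $f$ we thus get
\begin{equation}\label{eq:phi}
\|\varphi\|_*\le C\gamma,\qquad \|D_f\varphi[\dot f]\|_*\le C\gamma\,\tn{\dot f}.
\end{equation}
The hypersurface is $C^2$-close to $\lambda\cat$ on compact sets and is a graph for $r\ge R/2$. Hence it is embedded, and in $\{r\le R\}$ it satisfies $t>0$ away from its boundary. For $R\le r\le\ell$ its height is at least $Z(r)/C-C\sqrt h\,r-C\gamma$. This is positive, because
\[
\sqrt h\,\frac r{Z(r)}\le C\sqrt h\,\frac{\ell}{Z(\ell)}=\frac{C\rho}{\sqrt h}=o(1).
\]
Scaling back, we obtain a neck which satisfies (b).

\step{Step 5: the flux.} The constraint in \eqref{eq:neck} holds for every $f$. Thus \eqref{eq:fvneck} gives
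\[
DW_x(f)[\dot f]=\int_{\de B_\rho(x)}\big(a_p(\cdot,f,\nabla U)-a_p(\cdot,f,\nabla v)\big)\cdot\de_r\;\dot f\dif\hb .
\]
On $\de B_\rho(x)$ both gradients are $O(\sqrt h)$, so $a_{pp}=\mathrm{Id}+O(h)$ on the segment between them. Moreover $\hb\llcorner\de B_\rho(x)=(1+O(d^2))\,q\,\ell^{n-1}\sigma_x$. Using \eqref{eq:phi} we find
\[
j_x(f)=(1+O(h))\,\ell^{n-1}\big(Z'(\ell/\lambda)+\de_r\varphi|_{r=\ell}\big)=\lambda^{n-1}+O(\gamma).
\]
The errors are bounded in $\|\cdot\|_1$ together with their differentials in $f$. Since $\lambda$ is constant on the sphere, (c) follows from this and \eqref{eq:lambda}.
\end{proof}

The next proposition shows that $W_x(f)$ depends essentially only on the mean of $f$. We identify $m\in(h/\Lambda,\Lambda h)$ with a constant function in $\OO$.

\begin{proposition}[Energy of a neck]\label{prop:W}
For $f\in\OO$, $m\in(h/\Lambda,\Lambda h)$ and $x,x'\in S$,
\begin{align}
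W_x(f)&=W_x(m_x(f))+o(qd^2),\label{eq:W1}\\
\de_mW_x(m)&=q\big((m/h)^{n-1}+o(1)\big),\label{eq:W2}\\
|W_x(m)-W_{x'}(m)|&\le o(qh)\dist(x,x').\label{eq:W3}
\end{align}
\end{proposition}
\begin{proof}
We integrate $DW_x$ along the segment from $m_x(f)$ to $f$. Since $f-m_x(f)$ has zero mean, Proposition \ref{prop:neck}(c) bounds the result by $Cq\gamma\osc f\le Cq\gamma d\sqrt h$. This is $o(qd^2)$ by \eqref{eq:rel}, which proves \eqref{eq:W1}. Formula \eqref{eq:W2} is immediate from (c).

To prove \eqref{eq:W3}, we move $x$ with unit speed along a geodesic, with a parallel basis, and we work in the coordinates at $x$. The boundary value and the constraint do not change. By \eqref{eq:fvneck}, the derivatives of the energies of the neck and of the graph of $v$ therefore come only from the variation of $g_{ij}$ and $\kappa$. By \eqref{eq:metric}, the variation of $g_{ij}$ is $O(h)$ in the relevant region.

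Fix $\delta\in(0,1)$. Over $\{r\le\delta\rho\}$ the areas involved are at most $C\delta^nq$ and the volumes at most $C\delta^nqh$, so each derivative receives a contribution of at most $C\delta^nqh$. Over $\{\delta\rho\le r\le\rho\}$, Proposition \ref{prop:neck}(b) gives $|\nabla(U-v)|\le C_\delta d$, hence $|U-v|\le C_\delta d^2$. The variation of the integrand is Lipschitz in the height, and its derivative with respect to the slope is $O(h)$. So the two contributions of this region differ by at most $C_\delta qd^2=o(qh)$. Since $\delta$ is arbitrary, the derivative of $W_x(m)$ is $o(qh)$.
\end{proof}

\section{The model equation}\label{sec:model}
An admissible set may leave large parts of $S$ without necks. To keep the film thin also there, we add a penalization, which will be inactive at the end. Fix a smooth function $P_1$ which vanishes on $(-\infty,2]$, with $P_1'$ convex and $P_1'(3)\geq\max b$, and set $P(t)=hP_1(t/h)$. In view of Proposition \ref{prop:neck}(c), our model is
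\begin{equation}\label{eq:model}
-\Delta u+P'(u)+q\,(u/h)^{n-1}\sigma_X=b\qquad\text{on }S .
\end{equation}

We use the classical Schauder estimates for volume and single layer potentials, that is for transmission problems across a smooth interface; see \cite{LU,Mir}. At scale $d$ they state that a bounded weak solution of $-\Delta w=f+qj\sigma_X$ satisfies
\begin{equation}\label{eq:schauder}
\begin{aligned}
\|w\|_0&\le C\big(\sup|w|+d^2(\sup|f|+\sup|j|)\big),\\
\|w\|_1&\le C\big(\sup|w|+d^2(\sup|f|+\|j\|_0)\big),\\
\|w\|_2&\le C\big(\sup|w|+d^2(\|f\|_0+\|j\|_1)\big).
\end{aligned}
\end{equation}
The norms are piecewise, and the estimates also hold locally, with the left side on $B_d(x)$ and the right side on $B_{2d}(x)$. The constants are uniform among admissible sets.

We also use a standard extension of Cauchy data. Given $j$, there is $w_j\in\B_X$, vanishing outside the open balls $B_\rho(x)$, $x\in X$, such that
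\begin{equation}\label{eq:ext}
-\Delta w_j=qj\sigma_X+f_j,\qquad d^{-2}\|w_j\|_2+\|f_j\|_0\le C\|j\|_1 .
\end{equation}
It suffices to take in each ball a function with zero boundary value and the appropriate normal derivative.

\begin{lemma}\label{lem:reg}
For $w\in\B_X$ we have $\tn w\le C\big(h^{-1}\sup|w|+\|\Delta w\|_{\D_X}\big)$.
\end{lemma}
\begin{proof}
Assume that the bracket equals $1$, and write $-\Delta w=f+qj\sigma_X$. Then $|w-w_j|\le Ch$ and $|\Delta(w-w_j)|\le C$. The interior gradient estimate on balls of radius $\sqrt h$ gives $|\nabla(w-w_j)|\le C\sqrt h$, hence $|\nabla w|\le C\sqrt h$. The last estimate in \eqref{eq:schauder}, applied to $w-w(x)$ on $B_{2d}(x)$ for every $x\in S$, yields $d\|\nabla w\|_1\le C(d\sqrt h+d^2)$.
\end{proof}

\begin{proposition}\label{prop:model}
For every admissible $X$, equation \eqref{eq:model} has a unique positive solution $u^0_X\in\B_X$, and
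\begin{equation}\label{eq:u0}
h/C\le u_X^0\le3h,\qquad\tn{u_X^0}\le C .
\end{equation}
If $Y=X\cup\{x'\}$ is admissible too, then $\sup|u^0_X-u^0_Y|=o(h)$.
\end{proposition}
\begin{proof}
Both nonlinear terms are non-decreasing for $u>0$, and the second is strictly increasing. Testing with the positive part of the difference, we see that positive subsolutions lie below positive supersolutions. This gives uniqueness.

The constant $3h$ is a supersolution. Let $w_1$ be the function in \eqref{eq:ext} for $j\equiv1$. On $\underline u=\delta h-\delta^{n-1}w_1$ the left side of \eqref{eq:model} equals $-\delta^{n-1}f_1$. Hence $\underline u$ is a subsolution for a small fixed $\delta>0$, and $\underline u\geq\delta h/2$ since $d^2=o(h)$. So there is a weak solution $u$ between $\underline u$ and $3h$. The estimates \eqref{eq:schauder}, used in turn, give $\|u\|_2\le Ch$. Then $\|\Delta u\|_{\D_X}\le C$, and Lemma \ref{lem:reg} gives \eqref{eq:u0}.

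Let now $u=u^0_X$ and $u'=u_Y^0$. By comparison $u'\le u$. We test the equation of $u'$ with $u$, that of $u$ with $u'$, and subtract. Since $P'(t)/t$ and $t^{n-2}$ are non-decreasing, we get
\[
\int_Sb\,(u-u')\le q\int u\,(u'/h)^{n-1}\dif\sigma_{x'}\le Chd^{\,n}.
\]
The function $u-u'$ has Lipschitz constant $C\sqrt h$. If its maximum is $\tau h$, the left side is thus at least $\tau h(\tau\sqrt h)^n/C$. Therefore $\tau^{n+1}\le C(d/\sqrt h)^n=o(1)$.
\end{proof}

The linearization of \eqref{eq:model} at $u_X^0$ is
\[
L_Xw=-\Delta w+P''(u^0_X)\,w+(n-1)\frac qh\,(u^0_X/h)^{n-2}\,w\,\sigma_X .
\]

\begin{proposition}\label{prop:linear}
If $X\subset Y$ are admissible, then $L_X\colon\B_Y\to\D_Y$ is invertible and $\|L_X^{-1}\|\le C$.
\end{proposition}
\begin{proof}
The operator $L_X$ is positive definite on $H^1(S)$ and satisfies the weak maximum principle. Since $tP''(t)\geq P'(t)$ and $n-1\geq1$, equation \eqref{eq:model} gives
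\[
L_Xu_X^0\geq b\geq\min b>0 .
\]
Let $w$ be the weak solution of $L_Xw=f+qj\sigma_Y$, with a right side of norm one. Let $w_j$ be as in \eqref{eq:ext} for the set $Y$. As $w_j$ vanishes on the spheres and $|P''(u_X^0)w_j|\le Cd^2/h$, we have $|L_X(w-w_j)|\le C$. By the maximum principle $|w-w_j|\le Cu_X^0$, so $|w|\le Ch$. As before, \eqref{eq:schauder} gives $\|w\|_2\le Ch$. Hence $\|\Delta w\|_{\D_Y}\le C$, and we conclude by Lemma \ref{lem:reg}.
\end{proof}

\section{Existence of films with prescribed holes}\label{sec:films}
By \eqref{eq:u0} we can fix $\Lambda_0>2$ such that $u_X^0\geq2h/\Lambda_0$ and $\tn{u_X^0}\le\Lambda_0/2$ for every admissible $X$. We set
\[
\U_Y=\{u\in\B_Y: u>h/\Lambda_0,\ \tn u<\Lambda_0\}.
\]
We choose $\Lambda$ in Section \ref{sec:necks} so large that the restrictions of these functions to the spheres belong to $\OO$, and we write $W_x(u)$ for $W_x(u|_{\de B_\rho(x)})$. For admissible sets $X\subset Y$ and $u\in\U_Y$ we define
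\[
E_X(u)=A(u;S)+\int_SP(u)+\sum_{x\in X}W_x(u).
\]
By Lemma \ref{lem:area} and Proposition \ref{prop:neck}(c),
\begin{equation}\label{eq:DE}
DE_X(u)=-\Delta u-b+P'(u)+q\,(u/h)^{n-1}\sigma_X+\Rem_X(u),
\end{equation}
where $\Rem_X\colon\U_Y\to\D_Y$ is $o(1)$ together with its differential. Using \eqref{eq:osc} we deduce
\begin{equation}\label{eq:D2E}
\big\|L_X^{-1}\big(D^2E_X(u)-L_X\big)\big\|_{\B_Y\to\B_Y}\le\frac Ch\sup|u-u_X^0|+o(1)\qquad\forall u\in\U_Y .
\end{equation}

\begin{proposition}\label{prop:film}
There is $\delta_0>0$ such that, for every admissible $X$, the functional $E_X$ has exactly one critical point $u_X\in\U_X$ with $\sup|u_X-u_X^0|<\delta_0h$. It satisfies $\tn{u_X-u_X^0}=o(1)$. Moreover
\[
J(X):=E_X(u_X)
\]
is a smooth function of the points of $X$.
\end{proposition}
\begin{proof}
For $\delta_0$ small, \eqref{eq:D2E} shows that $u\mapsto u-L_X^{-1}DE_X(u)$ has Lipschitz constant at most $1/2$ on the convex set $\{u\in\U_X:\sup|u-u_X^0|<\delta_0h\}$. This set contains a ball of fixed radius around $u_X^0$, and by \eqref{eq:DE} the map moves $u_X^0$ by $o(1)$. The first two assertions follow.

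Let $X'$ be close to $X$. Choose diffeomorphisms $\Phi_{X'}$ of $S$, smooth in $X'$ and with $\Phi_X=\mathrm{id}$, which on each ball $B_\rho(x)$ carry the coordinates at $x$ to the coordinates at the corresponding point of $X'$. After pulling back by $\Phi_{X'}$, both \eqref{eq:model} and the equation $DE_{X'}=0$ become equations from $\B_X$ to $\D_X$ which are smooth in $X'$. Their linearizations are invertible. The implicit function theorem and uniqueness show that first $u^0_{X'}\circ\Phi_{X'}$, and then $u_{X'}\circ\Phi_{X'}$, are smooth in $X'$. Hence so is $J(X')$.
\end{proof}

We now estimate the effect of moving one hole. This requires turning the bound \eqref{eq:D2E}, which is in H\"older norms, into a bound on quadratic forms. We use a classical observation of Krein and Lax \cite{Lax}.

\begin{lemma}\label{lem:lax}
Let $T$ be a bounded operator on a Banach space, symmetric with respect to a continuous scalar product $(\cdot,\cdot)$. Then $|(Tw,w)|\le\|T\|\,(w,w)$ for every $w$.
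\end{lemma}
\begin{proof}
Let $s_i=(T^iw,T^iw)^{1/2}$; we may assume $s_1>0$. By symmetry $s_i^2\le s_{i-1}s_{i+1}$, so $s_i\geq s_0(s_1/s_0)^i$. On the other hand $s_i\le C_w\|T\|^i$. Hence $s_1\le\|T\|s_0$.
\end{proof}

\begin{proposition}[Moving one hole]\label{prop:move}
Let $x\in X$ and $x'\notin X$ be such that $Y=X\cup\{x'\}$ is admissible, and let $X'=Y\setminus\{x\}$. Set $u'=u_{X'}$ and $w=u'-u_X$. Then $\sup|w|=o(h)$ and
\begin{equation}\label{eq:move}
\begin{split}
J(X')-J(X)\geq{}&\Big(\frac12-o(1)\Big)\int_S|\nabla w|^2+W_x\big(m_{x'}(u')\big)-W_x\big(m_x(u')\big)\\
&-o(qd^2)-o(qh)\dist(x,x').
\end{split}
\end{equation}
\end{proposition}
\begin{proof}
By Propositions \ref{prop:model} and \ref{prop:film}, the functions $u_X$, $u'$ and $u_X^0$ are uniformly within $o(h)$ of $u_Y^0$. Thus $\sup|w|=o(h)$, and the right side of \eqref{eq:D2E} is $o(1)$ for $u$ on the segment from $u_X$ to $u'$, which lies in $\U_Y$. The operator in \eqref{eq:D2E} is symmetric for the scalar product $\langle L_X\cdot,\cdot\rangle$. By Lemma \ref{lem:lax}, along this segment
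\[
D^2E_X(u)[w,w]\geq(1-o(1))\langle L_Xw,w\rangle\geq(1-o(1))\int_S|\nabla w|^2 .
\]
Since the measure $DE_X(u_X)$ vanishes, Taylor's formula gives
\[
J(X')=E_X(u')+W_{x'}(u')-W_x(u')\geq J(X)+\Big(\frac12-o(1)\Big)\int_S|\nabla w|^2+W_{x'}(u')-W_x(u').
\]
We conclude by \eqref{eq:W1} and \eqref{eq:W3}.
\end{proof}

\section{Maximizing configurations}\label{sec:max}
In this section $C_0$ denotes constants which depend only on $S$ and $b$, and in particular \emph{not on $c$}. Let $r_0$ be the radius of a Euclidean $n$-ball of volume $1/(2b_0)$, where $b_0=\max b+2$. We require $8c\le r_0$.

Let $\mathcal K$ be the compact family of the sets of $k$ points of $S$ with mutual distances at least $4\rho$. By \eqref{eq:scales}, $k$ balls of radius $r_0d$ cannot cover $S$, so $\mathcal K$ is not empty. We fix a maximizer $X$ of $J$ in $\mathcal K$, and write $u=u_X$. Our aim is to show that neither the penalization nor the distance constraint is active. By \eqref{eq:DE},
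\begin{equation}\label{eq:pde}
-\Delta u=b-P'(u)+o(1)-q\big((u/h)^{n-1}+o(1)\big)\sigma_X ,
\end{equation}
where each $o(1)$ is a uniformly small function.

\subsection{Screening the necks}
We call $x'\in S$ \emph{free} if $\dist(x',X)\geq r_0d$. If $x\in X$ and $x'$ is free, then the set $X'$ in Proposition \ref{prop:move} belongs to $\mathcal K$. Hence the right side of \eqref{eq:move} is non-positive.

To find free points where $u$ is large, we follow Lieb's idea and spread the flux of each neck over a ball of radius $r_0d$. Let $G$ be the fundamental solution of $-\Delta$ in $\R^n$:
\[
G(r)=\frac{r^{2-n}}{(n-2)\omega}\quad(n\geq3),\qquad G(r)=-\frac{\log r}{2\pi}\quad(n=2).
\]
Define
\[
\psi(r)=\int_r^{r_0}\frac{\mathbf 1_{\{s>c\}}-(s/r_0)^n}{\omega s^{n-1}}\dif s\quad\text{for }r\le r_0,\qquad\psi(r)=0\quad\text{for }r\geq r_0 .
\]
On $[c,r_0]$ this function is non-increasing and $\psi\geq G-C_0$. On $[0,c]$ we have $\psi\geq\psi(c)-C_0$, so $\psi\geq0$ everywhere if $c$ is small. For $x\in X$ let $\psi_x=d^2\psi(\dist(\cdot,x)/d)$. A computation in polar coordinates gives
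\begin{equation}\label{eq:psi}
-\Delta\psi_x=(1+o(1))\,q\sigma_x-(2b_0+o(1))\,\mathbf 1_{B_{r_0d}(x)} .
\end{equation}
The function $\psi_X=\sum_{x\in X}\psi_x$ vanishes at the free points. Since the balls have bounded overlap, $0\le\psi_X\le Cd^2=o(h)$.

\subsection{The thickness of the film}

\begin{proposition}\label{prop:height}
We have $\max_Su=h+o(h)$, and $u(x)=h+o(h)$ for every $x\in X$.
\end{proposition}
\begin{proof}
We integrate \eqref{eq:pde} over $S$. Since $kq=\int_Sb$, we find
\[
\frac{\int_SP'(u)}{\int_Sb}+\frac1k\sum_{x\in X}\Big(\frac{u(x)}h\Big)^{n-1}=1+o(1).
\]
The first term is non-negative, and it vanishes if $\max u\le2h$. Hence
\begin{equation}\label{eq:minmax}
\min_Xu\le h+o(h),\qquad\max_Su\geq h-o(h).
\end{equation}

Let $x'$ be a maximum point of $u+\frac12\psi_X$. Near $x'$ we have $u\geq\max u-o(h)\geq h-o(h)$. So, by \eqref{eq:pde} and \eqref{eq:psi}, the singular part of $-\Delta(u+\frac12\psi_X)$ is non-positive near $x'$. If $x'$ were not free, the absolutely continuous part would be at most $b-b_0+o(1)<0$ near $x'$, against the maximum principle. Thus $x'$ is free.

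For any $x\in X$, \eqref{eq:move} now gives $W_x(m_{x'}(u'))\le W_x(m_x(u'))+o(qh)$. By \eqref{eq:W2} we have $\de_mW_x\geq q/C$, so $m_{x'}(u')\le m_x(u')+o(h)$. Since $\sup|u'-u|=o(h)$, this means $u(x')\le u(x)+o(h)$. Therefore $\max_Su\le\min_Xu+o(h)$, and we conclude by \eqref{eq:minmax}.
\end{proof}

\subsection{Separation of the holes}
We first estimate how much the film can relax when a hole is moved.

\begin{lemma}\label{lem:dual}
Let $x,x'\in S$ and $\delta=\dist(x,x')/d$. For every Lipschitz function $w$ on $S$,
\[
q\,|m_{x'}(w)-m_x(w)|^2\le d^2\big(2G(c)+C_0(1+\delta)\big)\int_S|\nabla w|^2 .
\]
\end{lemma}
\begin{proof}
Let $G_S$ be the Green function of $S$, and $\sigma=\sigma_{x'}-\sigma_x$. Then $|\int w\dif\sigma|^2\le\mathcal I\int|\nabla w|^2$, where $\mathcal I=\iint G_S\dif\sigma\dif\sigma$. We use the standard behaviour of $G_S$, see \cite[Chapter 4]{Aubin}, and the fact that the uniform probability measure on a Euclidean sphere of radius $\rho$ has energy $G(\rho)$.

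If $n\geq3$, then $G_S$ is bounded below and $G_S/G(\dist)\to1$ at the diagonal. Hence $\mathcal I\le(2+o(1))G(\rho)+C_0$, while $qG(\rho)=d^2G(c)$. If $n=2$, then $q=d^2$ and $|G_S-G(\dist)|\le C_0$. Hence
\[
\mathcal I\le2G(\rho)-2G(\delta d+2\rho)+C_0=2G(c)+\frac1\pi\log(\delta+2c)+C_0 .
\]
In both cases the lemma follows.
\end{proof}

\begin{proposition}\label{prop:sep}
If $c$ is small enough, depending only on $S$ and $b$, then for $k$ large the points of $X$ are at mutual distance larger than $5\rho$.
\end{proposition}
\begin{proof}
Assume that $x,x_*\in X$ are distinct and $\dist(x,x_*)\le5\rho$. We show that $J$ increases if $x$ is moved to a suitable free point.

\step{Step 1: choice of the new point.} Fix a smooth function $\phi$ on $S$ with
\[
C_0^{-1}\dist(\cdot,x)^2\le\phi\le C_0\dist(\cdot,x)^2,\qquad|\Delta\phi|\le1 .
\]
By Proposition \ref{prop:height}, \eqref{eq:pde} and \eqref{eq:psi}, there is a number $\tau=1-o(1)$ such that the singular part of $-\Delta(u+\tau\psi_X)$ is non-positive on all of $S$. Let $x'$ be a maximum point of $u+\tau\psi_X-\phi$. In the union of the balls $B_{r_0d}$ centered at $X$,
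\[
-\Delta(u+\tau\psi_X-\phi)\le b+1-2b_0+o(1)<0 .
\]
Hence $x'$ is free, and $\psi_X(x')=0$. Let $\delta=\dist(x,x')/d$.

\step{Step 2: the gain.} We compare the maximum with the mean over $\de B_\rho(x)$. On this sphere $\psi_x=d^2\psi(c)$, and $\psi_{x_*}\geq d^2\psi(6c)$ because the distance from $x_*$ lies between $3\rho$ and $6\rho$. Thus
\[
u(x')-\phi(x')\geq m_x(u)+\tau d^2\big(\psi(c)+\psi(6c)\big)-C_0\rho^2 .
\]
The ball $B_\rho(x')$ meets none of the spheres. There $|\Delta u|\le b_0$ by \eqref{eq:pde} and Proposition \ref{prop:height}. The Euclidean Laplacian of $u$ in the coordinates at $x'$ differs from $\Delta u$ by $O(d\sqrt h)$. Hence $m_{x'}(u)\geq u(x')-C_0\rho^2$, and for $k$ large
\begin{equation}\label{eq:gain}
m_{x'}(u)-m_x(u)\geq d^2\big(C_0^{-1}\delta^2+G(c)+G(6c)-C_0\big).
\end{equation}

\step{Step 3: conclusion.} Let $u'$ and $w$ be as in Proposition \ref{prop:move}. By \eqref{eq:gain} and Proposition \ref{prop:height}, both $m_x(u')$ and $m_{x'}(u')$ are $h+o(h)$. We use \eqref{eq:W2} in \eqref{eq:move}, together with $h\le d$. We obtain a number $\tilde q=(1+o(1))q$ such that
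\[
0\geq\Big(\frac12-o(1)\Big)\int_S|\nabla w|^2+\tilde q\big(m_{x'}(w)-m_x(w)\big)+\tilde q\big(m_{x'}(u)-m_x(u)\big)-o(qd^2)(1+\delta).
\]
By Lemma \ref{lem:dual} and Young's inequality, the sum of the first two terms is at least
\[
-(1+o(1))\,\tilde qd^2\big(G(c)+C_0(1+\delta)\big).
\]
We insert \eqref{eq:gain} and divide by $\tilde qd^2$. The terms $G(c)$ cancel up to $o(1)$. For $k$ large we are left with
\[
G(6c)\le C_0(1+\delta)-C_0^{-1}\delta^2 .
\]
The right side is bounded above by a constant which is independent of $\delta$ and $c$, while $G(6c)\to\infty$ as $c\to0$. This is a contradiction if $c$ was chosen small enough.
\end{proof}

\section{Proof of Theorem \ref{thm:precise}}\label{sec:proof}
We fix $c$ as in Proposition \ref{prop:sep} and take $k$ large. Let $X=\{x_1,\dots,x_k\}$ be a maximizer of $J$ in $\mathcal K$, and $u=u_X$.

\step{Step 1: the hypersurface.} By Proposition \ref{prop:height} we have $u<2h$, so the penalization vanishes. Since $DE_X(u)=0$, the graph of $u$ has mean curvature $\kappa$ over each piece. By Proposition \ref{prop:neck}(a), in each ball $B_\rho(x_i)$ the function $u$ coincides with the function $v$ associated with its boundary values. Let $\Omega_k$ be obtained from the subgraph of $u$ by replacing, over each of these balls, the subgraph with the corresponding neck. Let $\Sigma_k$ be its interface. By the definition of $W_x$,
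\begin{equation}\label{eq:JF}
F(\Omega_k)=J(X).
\end{equation}
The vanishing of the singular part of $DE_X(u)$ on $\de B_\rho(x_i)$ reads
\[
a_p(\cdot,u,\nabla U)\cdot\de_r=a_p(\cdot,u,\nabla u^+)\cdot\de_r ,
\]
where $U$ describes the neck and $u^+$ is the restriction of $u$ to the exterior of the ball. The tangential derivatives of $U$ and $u^+$ agree, so $\nabla U=\nabla u^+$ by the strict convexity of $a$. Near the sphere, $\Sigma_k$ is thus the graph of a $C^{1,1}$ solution of the prescribed mean curvature equation, which is smooth by elliptic regularity. By construction $\Sigma_k$ is properly embedded and satisfies (ii).

\step{Step 2: the contact angle.} Let $D_i$ and $\mu_i$ be the dry set and the multiplier of the $i$-th neck. We show that $\mu_1=0$; the other indices are treated in the same way. Let $X(s)$ be obtained by moving $x_1$ with initial velocity $\mu_1$. By Proposition \ref{prop:sep}, $X(s)\in\mathcal K$ for $|s|$ small. Hence $J(X(s))$ has a maximum at $s=0$.

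For $|s|$ small we still have $u_{X(s)}<2h$, so Step 1 and \eqref{eq:JF} apply to $X(s)$. By the proof of Proposition \ref{prop:film}, the necks and the exterior graph vary smoothly with $s$. When we add their first variations, the terms on the spheres cancel because $\Sigma_k$ is $C^1$. By \eqref{eq:fv} and \eqref{eq:fvneck},
\[
0=\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}J(X(s))=\sum_{i=1}^k\mu_i\cdot\frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\int_{D_i(s)}y\dif y ,
\]
where the $i$-th integral is computed in the fixed coordinates at $x_i$. For $i\neq1$ it vanishes identically. For $i=1$ we have $D_1(s)=T_s(\tilde D_s)$, where $\int_{\tilde D_s}y\dif y=0$ and $T_s$ is the change from the coordinates at $x_1(s)$ to those at $x_1$. Its derivative $\dot T$ at $s=0$ satisfies $\dot T(0)=\mu_1$ and $|D\dot T|\le C|\mu_1|$. Since $|y|\le C\e$ on $D_1$,
\[
0=\mu_1\cdot\int_{D_1}\big(\dot T+y\dive\dot T\big)\dif y\geq(1-C\e)\,|D_1|\,|\mu_1|^2 .
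\]
So all the multipliers vanish, and $\Theta=\theta$ on $\de\Sigma_k$ by \eqref{eq:neck}. Near its boundary, $\Sigma_k$ is a $C^{2,1/2}$ solution of an elliptic equation with a smooth oblique boundary condition. It is therefore smooth up to the boundary, which proves (i).

\step{Step 3: asymptotics.} Statement (iv) follows from Propositions \ref{prop:neck}(b) and \ref{prop:height}, since $\e$ is a constant multiple of $k^{-1/(n-1)}$. The Hausdorff convergence is clear. The parts of the necks over $\{r\le\sqrt{\e\rho}\}$ have total area at most $Ck(\e\rho)^{n/2}=o(1)$. The rest of $\Sigma_k$ is a graph with height and slope $o(1)$. Hence $\Sigma_k\to S$ as varifolds, and $\nu\cdot\de_t\to1$ outside a set of vanishing area. Finally, for $\phi\in C^1(S)$ the divergence theorem gives
\begin{equation}\label{eq:flux}
\sin\theta\int_{\de\Sigma_k}\phi\dif\hb=\int_{\Sigma_k}\big(\kappa\phi\,\nu\cdot\de_t-\dive_{\Sigma_k}(\phi\,\de_t)\big)\dif\hn\longrightarrow\int_S(\kappa+H)\phi .
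\end{equation}
This proves (iii) and completes the proof of Theorem \ref{thm:precise}.

Theorem \ref{thm:main} follows by taking $\kappa=0$ and any component $S$ of $\de\M$. The hypersurfaces $\Sigma_k$ are connected because $n\geq2$, and they are distinct because $\de\Sigma_k$ has $k$ components. \qed

\appendix
\section{Proof of Lemma \ref{lem:cat}}\label{app}
The problem is obtained from an elliptic boundary value problem of index zero by adding $n$ unknowns and $n$ equations. It is therefore enough to prove the estimate.

On the graphical end of $\cat$ consider $\beta=r^{2-n}-r^{3/2-n}$. Since $Z'=O(r^{1-n})$ and $|A_\cat|=O(r^{-n})$,
\[
-\mathcal J\beta=\tfrac12\big(n-\tfrac32\big)r^{-n-1/2}+O(r^{2-3n}).
\]
So there is $R_1$ such that $\beta\geq r^{2-n}/2$ and $-\mathcal J\beta\geq r^{-n-1/2}/8$ for $r\geq R_1$. In particular the maximum principle holds on $\{R_1\le r\le\ell\}$. Comparison with $\beta$ and Schauder estimates give
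\[
\|\psi\|_*\le C\Big(\|f_1\|_{**}+\|f_2\|_{C^{1,1/2}}+|\mu|+\sup_{\{r\le R_1\}}|\psi|\Big).
\]
Suppose that the estimate of the lemma fails along a sequence $\ell\to\infty$. We normalize $|\mu|+\sup_{\{r\le R_1\}}|\psi|=1$ and pass to the limit. This produces a non-zero pair $(\psi,\mu)$ on $\cat$ with
\[
\mathcal J\psi=0,\qquad\de_s\Big(\frac\psi{\sin\vartheta}\Big)=\mu\cdot y\ \text{ on }\de\cat,\qquad\int_{\de\cat}\psi\,y=0,\qquad|\psi|+r|\nabla\psi|\le Cr^{2-n}.
\]

Let $\psi_l(s)$ be the coefficient of $\psi$ along a spherical harmonic of degree $l$, and write $\psi_l=w\sin\vartheta=w\,r^{1-n}$. Since $\sin\vartheta$ solves the equation of degree one,
\[
(r^{1-n}w')'=(l-1)(l+n-1)\,r^{-1-n}w .
\]
The bound on $\psi$ gives $|w'|\le C$, so $r^{1-n}w'\to0$ at infinity. We distinguish three cases.
\begin{itemize}
\item If $l=1$, then $w'\equiv0$. The boundary condition gives $\mu=0$, and the integral condition gives $w\equiv0$.
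\item If $l\geq2$, then $w'(0)=0$. If $w(0)\ne0$, say $w(0)>0$, then $r^{1-n}w'$ is positive and increasing for $s>0$, which is impossible. Hence $w\equiv0$.
\item If $l=0$, the solutions with $w'(0)=0$ form a line. Dilations preserve the plane $\{t=0\}$ and the contact angle, so $\psi_0$ is a multiple of the Jacobi field $(y,t)\cdot\nu=t\cos\vartheta-r^{2-n}$. This field has a positive limit if $n\geq3$ and is unbounded if $n=2$. It is not $O(r^{2-n})$, so $\psi_0\equiv0$.
\end{itemize}
Thus $(\psi,\mu)=0$, a contradiction. \qed

\end{document}
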